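\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[comma,authoryear]{natbib}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\sz}{\mathfrak{s}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\begin{document}
\begin{center}
{\large\bf A Transfer Principle for Gaussian Approximation\\ of High Dimensional Time Series}

\bigskip
Claude. Autonomous unpublished manuscript
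\end{center}

\begin{abstract}
We show that Gaussian approximation bounds for independent vectors pass automatically to stationary time series. The error may be measured by any translation invariant distance that is convex and continuous in a natural sense, and the proof of the independent bound is never used. If the process has $q>2$ moments and the tail sums of its functional dependence measures decay with exponent $\alpha\ge 1/2-1/q$, the independent bound holds up to an arbitrarily small power of the sample size and a power of the logarithm of the dimension. This threshold for $\alpha$ is sharp, and we also find the optimal exponent below it. The long-run covariance matrix may be singular. A second theorem treats probabilities of general classes of sets. The proof uses matrix entropy to reduce the order of a $U$-statistic with positive semidefinite values.
\end{abstract}

\section{Introduction}

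Inference for the mean of a high-dimensional time series rests on replacing the law of the sample mean by a Gaussian law. Let $(X_i)$ be a mean zero stationary process in $\R^p$, and put
\[
S_n=\sum_{i=1}^nX_i,\qquad Z\sim\calN(0,\Sigma),\qquad \Sigma=\sum_{k=-\infty}^\infty\E(X_0X_k^\top).
\]
When $p$ grows with $n$, one needs a bound on $d(S_n/\sqrt n,Z)$ for a distance $d$ suited to the statistic at hand. For independent data many such bounds are known. See \citet{cck13}, \citet{cckk26} and \citet{lm26} for maxima and rectangles, \citet{bentkus} for convex sets, and \citet{emz} for the Wasserstein distance.

Each of these theories has been extended to time series by a separate argument. \citet{zw} did so for maxima, under polynomial decay of the functional dependence measures of \citet{wu05}. Other distances were treated by \citet{ccw}, \citet{ms} and \citet{lyz}. The usual tool is blocking. It uses the independent theorem as it stands, but it loses a fixed power of $n$, because long blocks are large summands. Rates that match the independent case have been obtained one problem at a time: by \citet{blw} and \citet{kw} for strong approximation in fixed dimension, by \citet{jirak} for the scalar Berry--Esseen theorem, and very recently by \citet{jpw} for rectangles. The last paper assumes moments of order $\log(pn)$ and relies on a detailed analysis of smoothed indicators of rectangles.

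In this paper we shall prove that, as far as the power of $n$ is concerned, no separate argument is needed. Suppose that $d$ has the mild structural properties listed in Section \ref{sec:main}, and that for some concave function $\varphi$ all independent mean zero vectors $\xi_1,\ldots,\xi_n$ satisfy
\begin{equation}\label{eq:indep}
d\Big(\sum_{i}\xi_i,\ \calN\big(0,\sum_i\Cov\xi_i\big)\Big)\le\varphi(\sz(\xi)),\qquad
\sz(\xi)=\Big(\sum_{i}\sum_{j=1}^p\E|\xi_{ij}|^q\Big)^{1/q}.
\end{equation}
We show that for every $\zeta>0$ the time series then satisfies
\begin{equation}\label{eq:intro}
d(S_n/\sqrt n,Z)\le C\,n^{\zeta}(\log 3pn)^{C}\,\varphi\big(\Upsilon_{q,\alpha}\,n^{-\min(\alpha,\,1/2-1/q)}\big),
\end{equation}
where $C=C(\zeta,q)$ and $\Upsilon_{q,\alpha}$ is the overall dependence adjusted norm of \citet{zw}. For i.i.d.\ data, (\ref{eq:indep}) gives a bound of order $\varphi(\Upsilon_{q,\alpha}n^{1/q-1/2})$. So dependence does not change the exponent once $\alpha\ge1/2-1/q$, whatever the distance. Any later improvement of an independent bound of the form (\ref{eq:indep}) is also an improvement for time series.

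The proof is an induction over time scales. The sum over a long block equals the sum over its $B$ sub-blocks plus a small interaction. Shuffling the sub-blocks leaves their total unchanged, and turns the interactions into a Gaussian vector whose covariance is a $U$-statistic of order $B$. This vector still depends on the sub-blocks. Removing the dependence one argument at a time would use the induction hypothesis $B$ times, which is worse than blocking. The main step is to replace the $U$-statistic by one of much smaller order while keeping all its terms positive semidefinite. This is possible because a positive semidefinite $p\times p$ matrix of trace one has entropy at most $\log p$.

Several ingredients have precedents. An independent theorem is applied conditionally in \citet{blw}. A Hoeffding decomposition that keeps the covariance as a sum of squares appears in \citet{jpw}. Our entropy inequality is the form of Holevo's bound used by \citet{nayak}. Low-degree approximation of positive semidefinite functions through matrix entropy is due to \citet{lrs}, and a related factorization with a positive remainder appears in \citet{psd26}. The colourings in Section \ref{sec:tree} are perfect hash families, as in \citet{ayz}.

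Section \ref{sec:ts} recalls the dependence measures. The transfer theorems, their optimality and two applications are in Section \ref{sec:main}. Section \ref{sec:tools} contains inequalities for Gaussian vectors with random covariance, which may be useful elsewhere. The main results are proved in Section \ref{sec:proofs}.

We close with some notation. Write $\|X\|_q=(\E|X|^q)^{1/q}$, and let $|\cdot|_\infty$ be the maximum norm. Let $u=(u_1,\ldots,u_p)$ be a random vector whose coordinates are real or lie in a Euclidean space, and let $\Gamma$ be a random positive semidefinite (p.s.d.) $p\times p$ matrix. We put
\[
\|u\|=\Big(\sum_j\E|u_j|^q\Big)^{1/q},\qquad [u]=(\langle u_j,u_k\rangle)_{j,k\le p},\qquad
\|\Gamma\|_*=\Big(\sum_j\E\,\Gamma_{jj}^{q/2}\Big)^{1/q}.
\]
Thus $\|[u]\|_*=\|u\|$, and $[u]=uu^\top$ for real coordinates. We write $U\oplus\Gamma$ for $U+\Gamma^{1/2}z$, where $z$ is a standard Gaussian vector independent of everything else. The letter $c$ denotes absolute constants. In the proofs, $C$ and the constant in $\lesssim$ depend at most on $\zeta$. Constants may change from line to line, and $n\ge2$ throughout.

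\section{High-dimensional Time Series}\label{sec:ts}

Let $\eps_i$, $i\in\mathbb Z$, be i.i.d.\ random elements, and let
\[
X_i=(X_{i1},\ldots,X_{ip})^\top=H(\ldots,\eps_{i-1},\eps_i),\qquad \E X_i=0,
\]
for a measurable map $H$. The law of the process may depend on $n$. Let $X_i'$ be the value of $X_i$ after $\eps_0$ is replaced by an independent copy. Following \citet{wu05} and \citet{zw}, define
\[
\delta_{i,q,j}=\|X_{ij}-X_{ij}'\|_q,\qquad \Delta_{m,q,j}=\sum_{i\ge m}\delta_{i,q,j},\qquad
\|X_{\cdot j}\|_{q,\alpha}=\sup_{m\ge0}(m+1)^\alpha\Delta_{m,q,j},
\]
and the uniform, overall and sub-exponential norms
\[
\Psi_{q,\alpha}=\max_{j}\|X_{\cdot j}\|_{q,\alpha},\qquad
\Upsilon_{q,\alpha}=\Big(\sum_{j}\|X_{\cdot j}\|_{q,\alpha}^q\Big)^{1/q},\qquad
\Phi_{\psi_\nu,\alpha}=\sup_{q\ge2}q^{-\nu}\Psi_{q,\alpha}.
\]
We assume $\Upsilon_{q,\alpha}<\infty$ for some $q>2$ and $\alpha>0$, so that $\Sigma$ exists. Nothing is assumed about the dependence between coordinates. Our bounds involve
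\[
\Theta_n=\Upsilon_{q,\alpha}\,n^{-\min(\alpha,\,1/2-1/q)},\qquad \ell=q+\frac1{q-2}+\log(3pn).
\]
The dependence on $q$ is explicit, so $q$ may grow with $n$. If $\Phi_{\psi_\nu,\alpha}<\infty$, the choice $q=2+\log(3pn)$ gives
\begin{equation}\label{eq:light}
\ell\le c\log(3pn),\qquad \Theta_n\le c\,\ell^\nu\Phi_{\psi_\nu,\alpha}\,n^{-\min(\alpha,1/2)}.
\end{equation}

\section{Gaussian Approximations}\label{sec:main}

Let $d$ be a pseudometric on the laws on $\R^p$ with finite $q$-th moments. We write $d(U,V)$ for the distance between the laws of $U$ and $V$.

\begin{assumption}\label{as:d}
There is a nondecreasing concave $\varphi:[0,\infty)\to[0,\infty)$ such that:
\begin{enumerate}
\item[(i)] $d(U+x,V+x)=d(U,V)$ for all $x\in\R^p$;
\item[(ii)] if the conditional laws of $U$ and $V$ given a $\sigma$-field are almost surely at distance at most $\Xi$, for a random variable $\Xi$, then $d(U,V)\le\|\Xi\|_q$;
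\item[(iii)] $d(U,V)\le\varphi(\|U-V\|)$;
\item[(iv)] inequality (\ref{eq:indep}) holds for all independent mean zero $\xi_1,\ldots,\xi_n$.
\end{enumerate}
\end{assumption}

Conditions (i) and (ii) hold for $\sup_{f}|\E f(U)-\E f(V)|$ over any translation invariant class of test functions. They also hold for the Wasserstein distance of any order in $[1,q]$, in any norm. Condition (iii) asks that a small perturbation have a small effect. Condition (iv) is the theorem to be transferred. Both $d$ and $\varphi$ may depend on $n$, $p$ and $q$.

\begin{thm}\label{th:main}
Let Assumption \ref{as:d} hold. For every $\zeta\in(0,1]$ there is a constant $C_\zeta$, depending only on $\zeta$, such that
\[
d(S_n/\sqrt n,Z)\le C_\zeta\,n^{\zeta}\,\ell^{c/\zeta}\,\varphi(\Theta_n).
\]
\end{thm}

\begin{rmk}[Optimality of the exponent]
Take $p=1$ and let $d$ be the quadratic Wasserstein distance. By (\ref{eq:ms}) below, $\varphi(x)=C_q x\sqrt{\log n}$ is admissible. In each of the following examples $\Upsilon_{q,\alpha}$ is bounded in $n$.

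First let the $X_i$ be i.i.d., equal to $\pm n^{1/q}$ with probability $1/(2n)$ each and to $0$ otherwise. Then $S_n$ has variance $n^{2/q}$ and $\P(S_n=0)\ge1/4$. So the distance is at least of order $n^{1/q-1/2}$.

Next let $X_i=n^{-1-\alpha}\sum_{k=0}^{n-1}\eps_{i-k}$ with standard Gaussian $\eps_i$. Then $\Sigma=n^{-2\alpha}$, while the variance of $S_n/\sqrt n$ is asymptotic to $2\Sigma/3$. So the distance has order $n^{-\alpha}$.

Hence the exponent in $\Theta_n$ cannot be improved for any $q$ and $\alpha$. In particular, the independent exponent is preserved for all distances exactly when $\alpha\ge1/2-1/q$. The same value separates the weaker and the stronger dependence cases in \citet{zw}. \qed
\end{rmk}

Bounds on probabilities of sets need some variance to be bounded below, so they do not fit Assumption \ref{as:d} directly. For $A\subset\R^p$ and $\eta>0$ let $A^\eta=A+[-\eta,\eta]^p$ and $A^{-\eta}=\{x:x+[-\eta,\eta]^p\subset A\}$. Let $\calA$ be a class of Borel sets closed under translations, positive dilations and the maps $A\mapsto A^{\pm\eta}$. Put
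\[
\rho(U,V)=\sup_{A\in\calA}|\P(U\in A)-\P(V\in A)|.
\]

\begin{assumption}\label{as:A}
The diagonal entries of $\Sigma$ equal one, and for some $\kappa\ge1$ and all $\eta>0$:
\begin{enumerate}
\item[(i)] $\P(Z\in A^\eta\setminus A^{-\eta})\le\kappa\eta$ for all $A\in\calA$;
\item[(ii)] $\rho\big(Z+\sum_i\xi_i,\ \calN(0,\Sigma+\sum_i\Cov\xi_i)\big)\le\kappa\eta$ whenever $Z,\xi_1,\ldots,\xi_n$ are independent, $\E\xi_i=0$ and $|\xi_i|_\infty\le\eta$.
\end{enumerate}
\end{assumption}

\begin{thm}\label{th:sets}
Let Assumption \ref{as:A} hold. For every $\zeta\in(0,1]$,
\begin{equation}\label{eq:sets}
\rho(S_n/\sqrt n,Z)\le C_\zeta\,n^\zeta\,\ell^{c/\zeta}\,\kappa^2\,\Psi_{2,\alpha}\,\Theta_n^{q/(q+1)}.
\end{equation}
\end{thm}

Suppose that $\Phi_{\psi_\nu,\alpha}$ is bounded and that $\kappa$ is a power of $\log(3pn)$. By (\ref{eq:light}), the right side of (\ref{eq:sets}) is then at most $n^{-\min(\alpha,1/2)+\zeta}$ times a power of $\log(3pn)$. So a near root-$n$ theorem for independent data, over any such class of sets, yields one for time series with $\alpha\ge1/2$. Proposition 1.7 of \citet{jpw} shows that the exponent $\min(\alpha,1/2)$ is optimal already for half-lines.

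\begin{rmk}
Our proof uses stationarity, and we make no claim for nonstationary series. We do not know whether $n^\zeta$ can be replaced by a power of $\log n$. For fixed $q$ we do not claim that the power $q/(q+1)$ in (\ref{eq:sets}) is optimal.
\end{rmk}

\subsection{Wasserstein Distance and Rectangles}

Let $\mathcal W_2$ be the quadratic Wasserstein distance for the Euclidean norm $|\cdot|_2$. Theorem 2.1 of \citet{ms} states that independent mean zero vectors satisfy
\begin{equation}\label{eq:ms}
\mathcal W_2\Big(\sum_i\xi_i,\calN\big(0,\sum_i\Cov\xi_i\big)\Big)\le C_q\,p^{1/2-1/q}n^{1/q}\sqrt{\log n}\,\Big(\frac1n\sum_i\big\||\xi_i|_2\big\|_q^2\Big)^{1/2}.
\end{equation}
By H\"older's inequality, Assumption \ref{as:d} holds with $\varphi(x)=C_q\,p^{1-2/q}x\sqrt{\log n}$. Since $\Upsilon_{q,\alpha}\le p^{1/q}\Psi_{q,\alpha}$, Theorem \ref{th:main} gives the following.

\begin{cor}
If $p\le n$ and $\alpha\ge1/2-1/q$, then for every $\zeta>0$,
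\[
\mathcal W_2(S_n/\sqrt n,Z)\le C_{\zeta,q}\,n^\zeta\,\Psi_{q,\alpha}\sqrt p\,(p/n)^{1/2-1/q}.
\]
\end{cor}

This is the rate (\ref{eq:ms}) for independent data. The time series bounds in \citet{ms}, which also cover partial sums of nonstationary series, have an exponent below $1/6$ in place of $1/2-1/q$.

Now let $\calA$ be the class of rectangles, including the empty set. Condition (i) of Assumption \ref{as:A} is Nazarov's inequality \citep[Lemma A.1]{cck17}, with constant $c\sqrt{\log(3p)}$. Consider a sum of independent mean zero vectors that are bounded by $\eta$ in the maximum norm, and suppose that the sum has unit variances. \citet[Theorem 1 and Proposition G.1]{cckk26} bound its Gaussian approximation error over rectangles by $c\,\eta\log^2(3p)$. Approximating $Z$ by sums of small bounded vectors and rescaling the coordinates, we get condition (ii) with $\kappa=c\log^2(3p)$.

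\begin{cor}
If $\Sigma$ has unit diagonal, the Gaussian approximation error of $S_n/\sqrt n$ over rectangles is at most $C_\zeta n^\zeta\ell^{c/\zeta}\Psi_{2,\alpha}\Theta_n^{q/(q+1)}$.
\end{cor}

For bounded $\Psi_{q,\alpha}$ this tends to zero if $p\le n^a$ with $a<\min(q/2-1,\alpha q)$. This matches the powers of $n$ allowed in \citet{zw}, and it needs only $q>2$. When moments of order $\log(pn)$ are available, the bound of \citet{jpw} has the same exponent and is sharper in the remaining factors. Their theorem does not apply to a fixed $q$.

\section{Gaussian Vectors with Random Covariance}\label{sec:tools}

Assumption \ref{as:d} is in force in this section. By concavity, $\varphi(\lambda x)\le\lambda\varphi(x)$ for $\lambda\ge1$, and hence $\|\varphi(\Xi)\|_q\le2\varphi(\|\Xi\|_q)$. So a bound in terms of $\varphi(\Xi)$ that is proved conditionally gives an unconditional bound in terms of $\varphi(\|\Xi\|_q)$. Also, adding an independent vector to $U$ and $V$ does not increase $d(U,V)$. We use these facts without comment.

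For martingale differences in a Euclidean space,
\begin{equation}\label{eq:mart}
\Big\|\sum_i\xi_i\Big\|_q^2\le q\sum_i\|\xi_i\|_q^2,
\end{equation}
and the same holds with $\|\cdot\|$ in place of $\|\cdot\|_q$. Rosenthal's inequalities hold with constant $cq$. See \citet{pinelis} for both.

\begin{lem}\label{lem:basic}
(i) Let $U=U_0+\sum_i\xi_i$ and $V=U_0+\sum_i\xi_i'$, with at most $n$ terms in each sum. Suppose that, given a $\sigma$-field $\calG$, the vector $U_0$ is constant, each sum has independent terms, and $U$ and $V$ have the same mean and covariance. Then $d(U,V)\le c\,\varphi(\sz(\xi)+\sz(\xi'))$.

(ii) For any jointly distributed $U,u,v$, we have $d(U\oplus[u],U\oplus[v])\le\varphi(\sqrt q\|u-v\|)$. In particular, $d(U\oplus\Gamma,U)\le\varphi(\sqrt q\|\Gamma\|_*)$.

(iii) For mean zero $U,V$, we have $d(\calN(0,\Cov U),\calN(0,\Cov V))\le\varphi(\sqrt q\|U-V\|)$.
\end{lem}

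\begin{proof}
For (i), centre the terms given $\calG$ and use (\ref{eq:indep}) to compare both sums with the same Gaussian law. For (ii), realize the Gaussian parts as $(\langle z,u_j\rangle)_j$ and $(\langle z,v_j\rangle)_j$ with one standard Gaussian $z$, and use Assumption \ref{as:d}(iii). For (iii), use a Gaussian vector with the covariance of $(U,V)$.
\end{proof}

\subsection{Shuffling}

The next lemma derives a permutation central limit theorem from (\ref{eq:indep}). The bound does not depend on the symmetric statistic $Y$, which may be large.

\begin{lem}\label{lem:shuffle}
Let $4\le N\le n$ be a power of two, and let $x_0,\ldots,x_{N-1}$ be i.i.d.\ with empirical measure $Q$. Let $Y$ be a function of the $x_i$ and of independent auxiliary variables that is symmetric in the $x_i$. Let $h_i$ be $\R^p$-valued functions with average $\bar h$, and let $C_i$ be p.s.d.-valued functions. Put $\beta^q=\sum_i(\|h_i(x_0)\|^q+\|C_i(x_0)\|_*^q)$. Then the distance between
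\[
\Big(Y+\sum_ih_i(x_i)\Big)\oplus\sum_iC_i(x_i)\quad\text{and}\quad
\Big(Y+\sum_iQh_i\Big)\oplus\sum_i(QC_i+\Cov_Qh_i)
\]
is at most $c\,\ell^2\varphi(\beta+\sqrt N\|\bar h(x_0)\|)$.
\end{lem}

\begin{proof}
For a function $h$ put $\Delta_h(x,x')=\frac12[h(x)-h(x')]$. Suppose that $s$ given points are assigned by a uniform permutation to functions $H_1,\ldots,H_s$ with average $\bar H$. By the variance formula of \citet{hoeffding}, the sum of the values has covariance equal to the average of $\sum_i\Delta_{H_i-\bar H}$ over pairs of points with distinct indices.

For $0\le m\le\log_2N$, divide the indices into consecutive groups of size $2^m$. Let $h_i^m$, $C_i^m$ and $D_i^m$ be the averages of $h_{i'}$, $C_{i'}$ and $\Delta_{h_{i'}-h_i^m}$ over the indices $i'$ in the group of $i$. Let $i^*$ be $i$ with binary digit $0$ flipped, and set
\[
V_m=\Big(Y+\sum_ih_i^m(x_i)\Big)\oplus\sum_i\big\{C_i^m(x_i)+D_i^m(x_i,x_{i^*})\big\}.
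\]
Then $V_0$ is the first vector in the lemma.

To compare $V_m$ with $V_{m+1}$, call a cell an orbit under flipping the binary digits $0$ and $m$. A cell has two or four elements, is closed under $i\mapsto i^*$, and is split evenly between two groups that merge at stage $m+1$. Condition on the unordered values in each cell and on the auxiliary variables. Then $Y$ is fixed. Using a separate Gaussian vector for each cell, the cells contribute independent terms.

In both $V_m$ and $V_{m+1}$, a cell has conditional mean $\sum h_i^{m+1}(x_i)$, and the $C$-terms contribute $\sum C_i^{m+1}(x_i)$ to its covariance. Here the sums run over the cell. The rest of the covariance is the average, over pairs of points of the cell, of
\[
\sum\big(D_i^m+\Delta_{h_i^m-h_i^{m+1}}\big)\ \text{ for }V_m,\qquad \sum D_i^{m+1}\ \text{ for }V_{m+1}.
\]
These agree, because $\Delta_h$ is quadratic in $h$ and a sum of squares splits into its parts within and between groups. By Jensen's inequality the cell terms have $\sz\le c\sqrt q\beta$. Lemma \ref{lem:basic}(i) gives $d(V_m,V_{m+1})\le c\sqrt q\,\varphi(\beta)$. At the last stage we reach
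\[
\Big(Y+\sum_iQh_i\Big)\oplus\sum_iQC_i\oplus\sum_{i\text{ even}}2D(x_i,x_{i+1}),\qquad D=\frac1N\sum_i\Delta_{h_i-\bar h}.
\]

Now condition on the odd variables. Repeat the argument for the even variables, with $h$-terms equal to zero and $C$-terms equal to $2D(\cdot,x_{i+1})$. This replaces the last covariance by $N(Q'\otimes Q'')D$, where $Q'$ and $Q''$ are the empirical measures of the two halves. A direct computation gives
\[
N(Q'\otimes Q'')D=\sum_i\Cov_Q(h_i-\bar h)+\frac14\sum_i[(Q'-Q'')(h_i-\bar h)].
\]
By (\ref{eq:mart}), coordinate $j$ of $(Q'-Q'')(h_i-\bar h)$ has $L^q$ norm at most $c\sqrt{q/N}\,\|h_{ij}-\bar h_j\|_q$. So the second sum has $\|\cdot\|_*\le c\sqrt q\beta$, and Lemma \ref{lem:basic}(ii) removes it.

Finally, $\sum_i\Cov_Qh_i=[v]$ for the array $v=(N^{-1/2}(h_i(x_s)-Qh_i))_{i,s}$. Replacing $h_i$ by $h_i-\bar h$ changes $v$ by at most $\sqrt N\|\bar h(x_0)\|$ in norm. Another use of Lemma \ref{lem:basic}(ii) completes the proof.
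\end{proof}

\subsection{Reducing the Order of a Random Covariance}

Let $P$ be a probability measure on a space $\Omega$. Consider an array of independent variables $x_{t,i}$ with law $P$, arranged in columns $t=1,\ldots,B$. For a function on $\Omega^B$, let $P_t$ integrate its $t$-th argument against $P$, and let $Q_t$ average that argument over column $t$. We write $P$ and $Q$ also for the products of these operators over all arguments. Norms of functions on $\Omega^B$ are taken under the product measure.

The Hoeffding components of $u$ are $u_I=\prod_{t\in I}(1-P_t)\prod_{t\notin I}P_t\,u$. For $0\le\gamma\le1$, the operator $T_\gamma u=\sum_I\gamma^{|I|}u_I$ is a Markov operator. The total influence of the coordinate $u_j$ is
\[
\Inf(u_j)=\sum_t\E|u_j-P_tu_j|^2=\sum_I|I|\,\E|u_{I,j}|^2 .
\]
The components are orthogonal under $P$. We first show that they may be treated as orthogonal under $Q$.

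\begin{lem}\label{lem:orth}
Suppose that every column has at least $M\ge9B^2q$ entries. For every $u$ there are functions $v,v'$ of the array such that
\[
[v]=Q[u],\qquad [v']=\sum_IQ[u_I],\qquad \|v-v'\|\le6B\sqrt{q/M}\,\|u\|,\qquad\|v'\|\le3\|u\|.
\]
\end{lem}

\begin{proof}
Let $f$ be a function of the $t$-th argument with values in a Euclidean space $\mathcal H$. Define
\[
\mathcal E_tf=(Q_tf,\ f-Q_tf),\qquad \mathcal D_tf=(P_tf,\ f-P_tf).
\]
Here the second entries are evaluated on column $t$ and regarded as elements of $L^2(Q_t;\mathcal H)$, which we identify with a fixed Euclidean space. Since $|\mathcal E_tf|^2=Q_t|f|^2$, Jensen's inequality shows that $\mathcal E_t$ has norm at most one between the corresponding $L^q$ spaces. By (\ref{eq:mart}),
\begin{equation}\label{eq:QP}
\|(Q_t-P_t)f\|_q\le2\sqrt{q/M}\,\|f\|_q .
\end{equation}
So $\mathcal D_t-\mathcal E_t$ has norm at most $\eta=3\sqrt{q/M}\le1/B$.

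These bounds hold for every $\mathcal H$, and the columns are independent. By Fubini's theorem they multiply under tensor products. Hence $\bigotimes\mathcal D_t-\bigotimes\mathcal E_t$ has norm at most $(1+\eta)^B-1\le2B\eta$. Take $v_j=(\bigotimes\mathcal E_t)u_j$ and $v_j'=(\bigotimes\mathcal D_t)u_j$. Each $\mathcal E_t$ preserves inner products in $L^2(Q_t)$, so $[v]=Q[u]$. The vector $v_j'$ is the direct sum of the $u_{I,j}$ evaluated on the array, which gives the formula for $[v']$.
\end{proof}

A p.s.d.-valued function has many factorizations $[u]$. After a little averaging, one of them has total influence of order $\log p$, however large $B$ is. For $x^0,x^1\in\Omega^B$ and $\sigma\in\{0,1\}^B$, write $x^\sigma=(x_t^{\sigma_t})_{t\le B}$.

\begin{lem}\label{lem:entropy}
Let $C$ be a p.s.d.-valued function on $\Omega^B$ with $\E C_{jj}\le va_j^2$ and $\|C_{jj}\|_{q/2}\le Va_j^2$ for all $j$, where $0<v\le V$. There is a function $u$ on $\Omega^{2B}$ such that
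\[
[u](x^0,x^1)=2^{-B}\sum_\sigma C(x^\sigma),\qquad \Inf(u_j)\le 5La_j^2\ \text{ for all }j,
\]
where $L=\frac q{q-2}\,v\log(3pV/v)$.
\end{lem}

\begin{proof}
We may assume that all $a_j>0$. For p.s.d.\ matrices let
\[
D(A\|A')=\tr(A\log A-A\log A'-A+A').
\]
This function is jointly convex \citep{lindblad}. Expanding in the two eigenbases and using $x\log(x/y)-x+y\ge(\sqrt x-\sqrt y)^2$ gives
\begin{equation}\label{eq:klein}
D(A\|A')\ge\tr\big\{(A^{1/2}-A'^{1/2})^2\big\}.
\end{equation}

Fix a probability vector $\mu$ with positive entries, and put $J={\rm diag}(\sqrt{\mu_j}/a_j)$. For fixed $x^0,x^1$ and uniform $\sigma$, let $A=JC(x^\sigma)J$, $\bar A=\E_\sigma A$, $\tau=\tr A$ and $\bar\tau=\tr\bar A$. Write $A_t=\E_\sigma(A|\sigma_1,\ldots,\sigma_t)$. Joint convexity, applied to the average over $\sigma_1,\ldots,\sigma_{t-1}$, gives
\begin{align*}
\sum_t\E_\sigma D\big(\E_\sigma(A|\sigma_t)\,\|\,\bar A\big)&\le\sum_t\E_\sigma D(A_t\|A_{t-1})
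=\E_\sigma\tr A\log A-\tr\bar A\log\bar A\\
&\le\E_\sigma\,\tau\log\tau-\bar\tau\log(\bar\tau/p).
\end{align*}
Now average over $x^0,x^1$. By Jensen's inequality the right side has mean at most $\E\{\tau\log(\tau/\E\tau)\}+(\E\tau)\log p$. Jensen's inequality under the density $\tau/\E\tau$ gives
\[
\E\Big\{\tau\log\frac{\tau}{\E\tau}\Big\}\le\frac q{q-2}\,(\E\tau)\log\frac{\|\tau\|_{q/2}}{\E\tau}.
\]
As $\E\tau\le v$ and $\|\tau\|_{q/2}\le V$, the mean is at most $L$.

Let $u_j$ be $a_j/\sqrt{\mu_j}$ times row $j$ of $\bar A^{1/2}$. Then $[u]$ is as required. The matrix $\E_\sigma(A|\sigma_t=1)$ does not depend on $x_t^0$, and $\E_\sigma(A|\sigma_t=0)$ does not depend on $x_t^1$. Conditional expectation is the best approximation in $L^2$, so (\ref{eq:klein}) yields
\[
\sum_j\mu_j\Inf(u_j)/a_j^2\le2L.
\]
For an arbitrary probability vector $\mu$, mixing it equally with the uniform vector gives a factorization for which this sum is at most $4L$.

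The vectors $(\Inf(u_j)/a_j^2)_{j\le p}$, over all factorizations, form a convex set, since $(\sqrt s\,u,\sqrt{1-s}\,u')$ is a factorization whenever $u$ and $u'$ are. If this set missed $(-\infty,5L]^p$, a separating hyperplane would give a probability vector $\mu$ for which the sum is always at least $5L$. This is a contradiction.
\end{proof}

From now on fix $\zeta\in(0,1]$ and set
\begin{equation}\label{eq:par}
K=n^{\zeta^2},\quad G=\lceil\zeta^{-2}\rceil,\quad \theta=\frac1{C_1K\ell^2},\quad\gamma=1-\theta,\quad k=\lceil\theta^{-1}\log n\rceil,
\end{equation}
where $C_1$ is a large constant depending on $\zeta$. Then $K^G\ge n$ and $\gamma^k\le1/n$. Halving every column $g$ times gives an array with $2^gB$ columns. For a function on $\Omega^{2^gB}$, the symbol $Q$ refers to this array. The next lemma reduces the order from $B$ to $k$.

\begin{lem}\label{lem:reduce}
Let each of the $B$ columns have $N$ entries, where $N$ is a power of two and $9\cdot8^GB^2q\le N\le n$. For every $r:\Omega^B\to\R^p$ there is a function $u$ on $\Omega^{2^GB}$, with $\|u\|\lesssim\|r\|$, such that
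\begin{equation}\label{eq:Gamma}
\Gamma=N\sum_{|I|\le k}\gamma^{|I|}Q[u_I]
\end{equation}
has the following properties.
\begin{enumerate}
\item[(i)] $d(U\oplus NQ[r],U\oplus\Gamma)\lesssim B\ell\,\varphi(N^{1/q}\|r\|)$ for every $U$, which may depend on the array.
\item[(ii)] $NP[r]-\E\Gamma$ is p.s.d., and $\|NP[r]-\E\Gamma\|_*\lesssim\|r\|$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $a_j=\|r_j\|_q$ and $C^0=[r]$. We construct p.s.d.-valued functions $C^g$ on $\Omega^{2^gB}$, $g\le G$, with
\begin{equation}\label{eq:inv}
\E C^g_{jj}\le K^{-g}a_j^2,\qquad \|C^g_{jj}\|_{q/2}\le4^ga_j^2.
\end{equation}
Given $C^g$, Lemma \ref{lem:entropy} provides $u^g$ with $Q[u^g]=QC^g$, $P[u^g]=PC^g$, $\|u_j^g\|_q\le2^ga_j$ and $\Inf(u_j^g)\le C_1\ell^2K^{-g}a_j^2$. This fixes $C_1$. Let
\[
w^g=(1-T_\gamma)^{1/2}u^g=\sum_I(1-\gamma^{|I|})^{1/2}u_I^g,\qquad C^{g+1}=[w^g].
\]
Since $1-\gamma^{|I|}\le\theta|I|$, we have $\E|w_j^g|^2\le\theta\Inf(u_j^g)\le K^{-g-1}a_j^2$. The Taylor coefficients of $\sqrt{1-z}$ have absolute sum $2$, and $T_\gamma$ is a contraction on $L^q$. Hence $\|w_j^g\|_q\le2^{g+1}a_j$. This proves (\ref{eq:inv}) for $g+1$.

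Consider the replacements
\begin{align*}
NQC^g=NQ[u^g]\ &\longrightarrow\ N\sum_IQ[u_I^g]=N\sum_I\gamma^{|I|}Q[u_I^g]+N\sum_IQ[w_I^g]\\
&\longrightarrow\ N\sum_{|I|\le k}\gamma^{|I|}Q[u_I^g]+NQC^{g+1}.
\end{align*}
They use Lemma \ref{lem:orth} once for $u^g$ and once for $w^g$. They also drop the terms with $|I|>k$, whose sum has $\|\cdot\|_*\le3(N\gamma^k)^{1/2}\|u^g\|\lesssim\|r\|$ by the same lemma. By Lemma \ref{lem:basic}(ii), the cost is $\lesssim Bq\,\varphi(\|r\|)$.

After $G$ rounds the remainder is $NQC^G$. It is an average, over cyclic shifts of the columns, of $2^G$ times a sum of $N/2^G$ independent copies of $C^G$. Rosenthal's inequality for nonnegative variables and (\ref{eq:inv}) give
\[
\|NQC^G_{jj}\|_{q/2}\lesssim q\,(NK^{-G}+N^{2/q})a_j^2\lesssim qN^{2/q}a_j^2.
\]
So the remainder can be dropped at cost $\lesssim q\,\varphi(N^{1/q}\|r\|)$.

We are left with $N\sum_{g<G}\sum_{|I|\le k}\gamma^{|I|}Q[u_I^g]$, and we must write it in the form (\ref{eq:Gamma}). Each argument of $u^g$ corresponds to a union of columns of the finest array. Let $\sigma$ run over all ways of choosing one of these columns for each argument. Define $\bar u^g(x)=(u^g(x^\sigma))_\sigma$, with the normalized Euclidean norm in $\sigma$. Then $\|\bar u^g\|\le\|u^g\|$ and $\sum_{|I|=s}Q[\bar u_I^g]=\sum_{|I|=s}Q[u_I^g]$ for every $s$. Taking $u=(\bar u^0,\ldots,\bar u^{G-1})$ proves (i).

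By orthogonality, $PC^g=\sum_I\gamma^{|I|}P[u_I^g]+PC^{g+1}$. Therefore
\[
NP[r]-\E\Gamma=NPC^G+N\sum_{g<G}\sum_{|I|>k}\gamma^{|I|}P[u_I^g].
\]
This matrix is p.s.d.\ and its $j$-th diagonal entry is $\lesssim a_j^2$, which proves (ii).
\end{proof}

\section{Proofs}\label{sec:proofs}

It suffices to prove the theorems with $n^{c\zeta}$ in place of $n^\zeta$. We keep the parameters (\ref{eq:par}) and set $B=\lceil n^\zeta\rceil$.

\subsection{Hierarchical Sums}\label{sec:tree}

A model of depth $0$ consists of a random element $x$ and a mean zero vector $W(x)=r_0(x)$ in $\R^p$. A model of depth $l\ge1$ has the form
\[
x=(\omega,x_1,\ldots,x_B),\qquad W(x)=r_l(x)+\sum_{t=1}^BW'(x_t).
\]
Here the $x_t$ are independent copies of the random element of a model $W'$ of depth $l-1$, the variable $\omega$ is independent of them, and $\E r_l=0$. A model thus involves functions $r_0,\ldots,r_l$. We define the size of $N$ copies of it as
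\[
\max_{0\le m\le l}\,(NB^{l-m})^{1/q}\|r_m\|.
\]

\begin{prop}\label{prop:tree}
Let Assumption \ref{as:d} hold. Let $U$ be the sum of $N$ independent copies of a model of depth $l$, with $NB^l\le n$ and size at most $b$. Then
\[
d(U,\calN(0,\Cov U))\lesssim n^{c\zeta}\ell^{c/\zeta}\varphi(b).
\]
\end{prop}

\begin{proof}
We prove a bound $M_l\varphi(b)$ by induction on $l$. By (\ref{eq:indep}) we may take $M_0=1$. We shall show that one may take
\begin{equation}\label{eq:rec}
M_l= CK^4\ell^{16}M_{l-1}+C(B\ell)^c.
\end{equation}
Since $l\le1/\zeta$ and $K^{4/\zeta}=n^{4\zeta}$, this proves the proposition. What matters is that no power of $B$ multiplies $M_{l-1}$.

Write $V\approx V'$ if $d(V,V')\lesssim(B\ell)^c\varphi(b)$. We use this relation at most $C(B\ell)^c$ times. Splitting $N$ according to its binary digits costs a factor $c\ell$, so we assume that $N$ is a power of two.

\medskip\noindent
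{\it Step 1. Removing the linear part.} We may assume that $\omega$ is absent and that $r_l$ is symmetric. Indeed, attach to each $x_t$ an independent uniform key and its own copy of $\omega$. Evaluate $r_l$ with the $x_t$ sorted by key, using the copy of $\omega$ with the smallest key. This changes neither the law of $W$ nor the size.

Now $h(x_t)=\E(r_l|x_t)$ is the same function for all $t$. The linear map $f\mapsto(\E(f|x_t)-\E f)_{t\le B}$ has norm at most $1$ from $L^2$ to $\ell^2(L^2)$ and at most $2$ from $L^\infty$ to $\ell^\infty(L^\infty)$. By the Riesz--Thorin theorem, $B^{1/q}\|h\|\le2\|r_l\|$. These $L^2$ and $L^q$ bounds hold in each coordinate, so Rosenthal's inequality gives $\|\sum_th(x_t)\|\le cq\|r_l\|$.

Add $h$ to $r_{l-1}$, still call the resulting model $W'$, and put $r=r_l-\sum_th(x_t)$. We obtain an i.i.d.\ array $x_{t,i}$, $t\le B$, $i\le N$, with
\[
U=Y+\sum_ir(x_{1,i},\ldots,x_{B,i}),\qquad Y=\sum_{t,i}W'(x_{t,i}).
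\]
The $NB$ copies of $W'$ have size at most $3b$. Moreover,
\begin{equation}\label{eq:deg}
\E(r|x_t)=0,\qquad N^{1/q}\|r\|\lesssim\ell b,\qquad \Cov U=NB\Cov W'+NP[r].
\end{equation}

Let $B'=2^GB$, and let $F$ be the least power of two exceeding $k\log_2(B'+1)$. Then $k\lesssim K\ell^3$ and $F\lesssim K\ell^4$. If $N<9\cdot8^GB^2qF$, then $\|U-Y\|\le\sqrt{qN}\|r\|\lesssim(B\ell)^cb$. In that case the induction hypothesis for $Y$ and Lemma \ref{lem:basic}(iii) finish the proof. So we assume $N\ge9\cdot8^GB^2qF$.

\medskip\noindent
{\it Step 2. Making the interaction Gaussian.} Write $Q_{\le t}=Q_1\cdots Q_t$, and let $x_{>t,i}$ be the entries of row $i$ after column $t$. For $0\le t\le B$ put
\[
U_t=\Big(Y+\sum_i(Q_{\le t}r)(x_{>t,i})\Big)\oplus\sum_i\Cov_{Q_{\le t}}r(\,\cdot\,,x_{>t,i}),
\]
so that $U_0=U$. Condition on all columns except $t$. Apply Lemma \ref{lem:shuffle} to column $t$ with
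\[
h_i(x)=(Q_{<t}r)(x,x_{>t,i}),\qquad C_i(x)=\Cov_{Q_{<t}}r(\,\cdot\,,x,x_{>t,i}).
\]
By the law of total covariance, the two vectors in that lemma are $U_{t-1}$ and $U_t$. Jensen's inequality gives $\|\beta\|_q\le2N^{1/q}\|r\|$. The function $\bar h(x)$ is an average, over cyclic shifts of the first $t-1$ columns, of means of $N$ independent terms. These terms are centred by (\ref{eq:deg}). So $\sqrt N\|\bar h(x_{t,1})\|\le\sqrt q\|r\|$, with the norm taken over the whole array. Hence $U_{t-1}\approx U_t$, and
\[
U\approx(Y+NQr)\oplus N\Cov_Qr.
\]

Expand $Q=\prod_t\{P_t+(Q_t-P_t)\}$. Terms with fewer than two factors $Q_t-P_t$ annihilate $r$, by (\ref{eq:deg}). Group the other terms by the last two such factors, and use (\ref{eq:QP}) twice. This gives $\|NQr\|\le2B^2q\|r\|$. As $Q[r]=\Cov_Qr+[Qr]$, we obtain $U\approx Y\oplus NQ[r]$. Lemma \ref{lem:reduce} now gives
\[
U\approx Y\oplus\Gamma,\qquad \Gamma=N\sum_{|I|\le k}\gamma^{|I|}Q[u_I],\qquad N^{1/q}\|u\|\lesssim\ell b.
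\]
From now on $x_{t,i}$ denotes the finest array, with $B'$ columns and $N/2^G$ rows.

\medskip\noindent
{\it Step 3. Separating the terms.} A uniform random colouring of the columns with $k^2$ colours is injective on a given set of at most $k$ columns with probability at least $1/2$. There are at most $(B'+1)^k<2^F$ such sets. So there are colourings $\chi_1,\ldots,\chi_F$ such that, for each $I$ with $|I|\le k$, some $\chi_{f(I)}$ is injective on $I$.

Divide the rows into $F$ equal bands, and let $Q^f$ be the analogue of $Q$ for band $f$. Each band has at least $9B'^2q$ rows. Put
\[
\Gamma'=N\sum_{|I|\le k}\gamma^{|I|}Q^{f(I)}[u_I].
\]
We pass from $\Gamma$ to $\Gamma'$ one column at a time. At any stage, let $\Lambda_{t,f}(x)$ be the sum of $\gamma^{|I|}[u_I]$ over the sets $I\ni t$ with $f(I)=f$. Here argument $t$ is set to $x$, and each other argument is averaged over its whole column or over band $f$ of it, according to the stage.

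For fixed $x$, the functions $\gamma^{|I|/2}u_I$ with $I\ni t$ are the Hoeffding components of $(1-P_t)T_{\sqrt\gamma}u$ in the other arguments. So Lemma \ref{lem:orth} gives the first of the bounds
\begin{equation}\label{eq:load}
\|\Lambda_{t,f}(x_{t,1})\|_*\le3\|(1-P_t)T_{\sqrt\gamma}u\|,\qquad
\sum_t\|(1-P_t)T_{\sqrt\gamma}u\|^q\le2^q\theta^{-1}\|u\|^q.
\end{equation}
The second follows by interpolation as in Step 1. The $L^\infty$ bound is $2$, and the square of the $L^2$ bound is $\max_ss\gamma^s\le1/\theta$.

When column $t$ has been restricted to the bands, the terms that involve it are $\sum_f\sum_{i\in\text{band }f}2^GF\Lambda_{t,f}(x_{t,i})$. Before the restriction they are $N\sum_fQ_t\Lambda_{t,f}$. Given the other columns, these are the two covariances in Lemma \ref{lem:shuffle} with $h_i=0$. The remaining Gaussian part may be included in $Y$. By (\ref{eq:load}), $\|\beta\|_q\lesssim\sqrt F\ell b$. Hence $Y\oplus\Gamma\approx Y\oplus\Gamma'$.

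\medskip\noindent
{\it Step 4. Using the induction hypothesis.} Partition the variables into at most $Fk^2$ classes. A class consists of the $x_{t,i}$ with $i$ in one band $f$ and $t$ in one colour class $T$ of $\chi_f$. Only the terms with $f(I)=f$ involve band $f$, and each of them involves at most one column of $T$. So $\Gamma'$ is additive in the variables of any one class.

We remove the classes one at a time. If $m$ variables have been removed and $\calG$ is generated by the others, the current vector is
\begin{equation}\label{eq:state}
\sum_{\text{remaining}}W'(x_{t,i})\ \oplus\ \big\{m\Cov W'+\E(\Gamma'|\calG)\big\}.
\end{equation}
Take a remaining class, and condition on the remaining variables outside it. Then
\[
\E(\Gamma'|\calG)=\Gamma_0+\sum_{t\in T}\sum_{i\in\text{band }f}C_t(x_{t,i}),
\]
where $\Gamma_0$ is a fixed p.s.d.\ matrix and $C_t$ is $2^GF\Lambda_{t,f}$ integrated over the removed variables. Let $\sigma^q=\sum_{t,i}\|C_t(x_{t,i})\|_*^q$, computed conditionally and summed over the class. By (\ref{eq:load}) and Jensen's inequality,
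\[
\|\sigma\|_q\lesssim\sqrt F\,\theta^{-1/2}N^{1/q}\|u\|\lesssim K\ell^4b.
\]

Let $\bar C$ be the average of $C_t$ over $t\in T$. Condition further on the unordered values in each row of the class. The sum of the $W'(x_{t,i})$ is then fixed, the rows are independent, and $\sum_tC_t(x_{t,i})$ has conditional mean $\sum_t\bar C(x_{t,i})$. The Gaussian terms of the rows have $\sz\le\sqrt{B'q}\,\sigma$. By Lemma \ref{lem:basic}(i), we may replace every $C_t$ by $\bar C$, up to the relation $\approx$.

Undo the conditioning on the rows. The class now contributes
\[
\sum_{t,i}\big\{W'(x_{t,i})+\bar C(x_{t,i})^{1/2}z_{t,i}\big\},
\]
with independent standard Gaussian $z_{t,i}$. This is a sum of independent copies of one model of depth $l-1$, in which the Gaussian term is added to $r_{l-1}$. Its size is at most $3b+\sqrt q\sigma$. By the induction hypothesis, we can replace it by a Gaussian vector with the same conditional covariance at cost $\lesssim M_{l-1}K\ell^5\varphi(b)$. The result is exactly (\ref{eq:state}) with this class removed.

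When all classes have been removed, the law is $\calN(0,NB\Cov W'+\E\Gamma')$. Since $\E\Gamma'=\E\Gamma$, Lemma \ref{lem:reduce}(ii) and (\ref{eq:deg}) show that this law is $\approx\calN(0,\Cov U)$. There are $Fk^2\lesssim K^3\ell^{10}$ classes. Including the factor $c\ell$ from the binary splitting, we obtain (\ref{eq:rec}).
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

For a finite interval $J$ of integers, let $\calF_J=\sigma(\eps_s:s\in J)$ and
\[
W_J=\sum_{i\in\mathbb Z}\E(X_i|\calF_J),\qquad W_m=W_{[1,m]}.
\]
These vectors are independent over disjoint intervals, and the law of $W_J$ depends only on $|J|$. Let $\mathcal P^s=\E(\cdot|\eps_i,\,i\le s)-\E(\cdot|\eps_i,\,i<s)$. The usual approximating martingale $\tilde S_m=\sum_{s=1}^m\sum_{i\ge s}\mathcal P^sX_i$ has covariance $m\Sigma$. Let $Z_v\sim\calN(0,v\Sigma)$. For $m\le n$ put
\[
\psi(m)^2=\sum_{s=1}^ms^{-2\alpha}\le\min\{m,\ \ell\,m^{\max(0,1-2\alpha)}\}.
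\]

\begin{lem}\label{lem:add}
For adjacent intervals $J,J'$ of lengths at most $m$,
\[
\|W_{J\cup J'}-W_J-W_{J'}\|\le2\sqrt q\,\psi(m)\Upsilon_{q,\alpha}.
\]
Also $\|S_m-W_m\|+\|S_m-\tilde S_m\|\le6\sqrt q\,\psi(m)\Upsilon_{q,\alpha}$. The same bounds hold for a single coordinate $j$ and any $q\ge2$, with $\|X_{\cdot j}\|_{q,\alpha}$ in place of $\Upsilon_{q,\alpha}$.
\end{lem}

\begin{proof}
It suffices to treat one coordinate, and we omit $q$ and $j$ from the notation. Adding $\eps_s$ to any set of conditioning innovations changes the conditional mean of $X_i$ by at most $\delta_{i-s}$ in $L^q$. In particular the series defining $W_J$ converges.

Let $J$ end at $0$ and let $J'$ start at $1$. The terms with $i\le0$ cancel, so the first difference equals
\[
\sum_{i\ge1}\{\E(X_i|\calF_{J\cup J'})-\E(X_i|\calF_{J'})\}-\sum_{i\ge1}\E(X_i|\calF_J).
\]
Reveal the $\eps_s$, $s\in J$, one at a time. Each of the two sums becomes a martingale with increments of norm at most $\Delta_{1-s}$. Now apply (\ref{eq:mart}).

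Next,
\begin{align*}
S_m-W_m&=\{S_m-\E(S_m|\calF_{[1,m]})\}-\sum_{i>m}\E(X_i|\calF_{[1,m]}),\\
S_m-\tilde S_m&=\sum_{s\le0}\mathcal P^sS_m-\sum_{s=1}^m\sum_{i>m}\mathcal P^sX_i.
\end{align*}
In each line the last term is bounded as before. The first term is a sum of martingale increments indexed by $s\le0$, with norms at most $c_s=\sum_{i=1}^m\delta_{i-s}\le\Delta_{1-s}$. We have $\sum_{s\le-m}c_s^2\le m\Delta_m^2$ and $m^{1-2\alpha}\le\psi(m)^2$. So (\ref{eq:mart}) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $m\le n$ and $b_0=\sqrt n\,\Theta_n=\Upsilon_{q,\alpha}n^{\max(1/q,1/2-\alpha)}$. Write $m=\sum_lN_lB^l$ with $0\le N_l<B$, and cut $[1,m]$ into $N_l$ intervals of length $B^l$ for each $l\le1/\zeta$. By Lemma \ref{lem:add},
\begin{equation}\label{eq:cut}
W_m=\sum_JW_J+E,\qquad \|E\|\lesssim B\ell b_0.
\end{equation}

If $|J|=B^l$, then $W_J$ is a model of depth $l$. Here $r_0=W_{\{s\}}$, and for $h\ge1$ the function $r_h$ is $W$ of an interval of length $B^h$ minus the sum of $W$ over its $B$ equal parts. We have $\|r_0\|\le\Upsilon_{q,\alpha}$ and $\|r_h\|\le2B\sqrt q\,\psi(B^h)\Upsilon_{q,\alpha}$. Therefore
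\begin{equation}\label{eq:levels}
(n/B^h)^{1/q}\|r_h\|\le2B\ell b_0\qquad\text{whenever }B^h\le n.
\end{equation}

Apply Proposition \ref{prop:tree} for each $l$. This replaces $\sum_JW_J$ by a Gaussian vector with the same covariance. By Lemma \ref{lem:add} and (\ref{eq:cut}), each of $S_m$, $W_m$ and $\tilde S_m$ is within $CB\ell b_0$ of $\sum_JW_J$ in norm. Assumption \ref{as:d}(iii) and Lemma \ref{lem:basic}(iii) now give
\begin{equation}\label{eq:final}
d(S_m,Z_m)+d(W_m,Z_m)\lesssim n^{c\zeta}\ell^{c/\zeta}\varphi(b_0),\qquad m\le n.
\end{equation}
The theorem is (\ref{eq:final}) for the process $X_i/\sqrt n$ and $m=n$.
\end{proof}

\subsection{Proof of Theorem \ref{th:sets}}

We apply (\ref{eq:final}) to a smoothed distance. We then remove the smoothing by an induction on the sample size, of the kind used by \citet{lopes}.

\begin{proof}
For $v>0$ let $d_v(U,V)=\rho(U+Z_v,V+Z_v)$, with $Z_v$ independent of $(U,V)$. We claim that $d_v$ satisfies Assumption \ref{as:d} with $\varphi(x)=c\kappa\ell x/\sqrt v$. Conditions (i) and (ii) are clear. Assumption \ref{as:A}(i) gives
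\begin{equation}\label{eq:cont}
d_v(U,V)\le\kappa\,\E|U-V|_\infty/\sqrt v,
\end{equation}
and so (iii) holds. For (iv), let $s=\sz(\xi)$, and let $\xi_i''$ be the centred version of $\xi_i1\{|\xi_i|_\infty>s\}$. Then $\E|\sum_i\xi_i''|_\infty\le2s$. Each coordinate of this sum has variance at most $s^2$, so its Gaussian counterpart has expected maximum norm at most $c\ell s$. The vectors $\xi_i-\xi_i''$ are bounded by $2s$. Thus (iv) follows from (\ref{eq:cont}) and Assumption \ref{as:A}(ii).

Since $\Sigma$ has unit diagonal, $\Upsilon_{q,\alpha}\ge\Psi_{2,\alpha}\ge1$. We may assume $\Theta_n\le1$. Put
\[
\lambda=\Theta_n^{-1/(q+1)},\qquad\tau=\lambda^{-q}=\lambda\Theta_n\ge1/n,\qquad
\beta=C n^{c\zeta}\ell^{c/\zeta}\lambda b_0,\qquad R=CB\ell\Psi_{2,\alpha}.
\]
If the constants are large enough, the following statements hold for all $m\le n$.
\begin{enumerate}
\item[(a)] $\rho(W_m+Z_v,Z_{m+v})\le\kappa\beta/\sqrt v$ for all $v>0$.
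\item[(b)] $\P(|S_m-W_m|_\infty>\beta)\le\tau$. Also $\P(|W_m-\sum_JW_J|_\infty>\beta)\le\tau$ for any partition of $[1,m]$ into at most $3\ell$ intervals $J$.
\item[(c)] $\P(|W_m|_\infty>R\sqrt m+\beta)+\P(|Z_m|_\infty>R\sqrt m)\lesssim\tau$.
\end{enumerate}
Statement (a) is (\ref{eq:final}) for $d_v$. Statement (b) follows from Lemma \ref{lem:add} and Markov's inequality.

For (c), use (\ref{eq:cut}) and collect the terms $r_h$ by level. There are at most $1+1/\zeta$ levels. The terms of one level are independent and centred, and by (\ref{eq:levels}) they have $\sz\le s:=2B\ell b_0$. By Lemma \ref{lem:add} with $q=2$, each coordinate of their sum has variance at most $cB^2m\Psi_{2,\alpha}^2$. Truncating them at maximum norm $\lambda s$ changes the sum with probability at most $\tau$, and changes its mean by at most $s$. Bernstein's inequality bounds the truncated sum by $c\ell(B\Psi_{2,\alpha}\sqrt m+\lambda s)$, outside an event of probability $1/n$. Markov's inequality for $E$ and the Gaussian tail bound complete the proof of (c).

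By Assumption \ref{as:A}(i), for any $U,V$ and $\eta>0$,
\begin{equation}\label{eq:smooth}
\rho(U,Z_m)\le\rho(V,Z_m)+\kappa\eta/\sqrt m+\P(|U-V|_\infty>\eta).
\end{equation}
Let $\rho_m=\rho(W_m,Z_m)$ and $m_0=\lceil(64\kappa\beta)^2\rceil$. We prove by induction on $m\le n$ that
\begin{equation}\label{eq:ind}
\rho_m\lesssim\ell\,(\kappa^2R\beta/\sqrt m+\tau).
\end{equation}
This is trivial for $m<2m_0$. Otherwise choose $I\ge0$ with $m/4<2^Im_0\le m/2$. Cut $[1,m]$ into a first interval of length $m_0$, then intervals of lengths $2^im_0$ for $0\le i<I$, and a last interval of length $m'=m-2^Im_0\ge m/2$.

Replace $W_m$ by the sum of the independent vectors $W_J$ over these intervals, and replace the first of them by an independent $Z_{m_0}$. By (b), (c) and (\ref{eq:smooth}) with $\eta=4R\sqrt{m_0}$, the cost is $\lesssim\kappa^2R\beta/\sqrt m+\tau$.

Next, for $v=2^im_0$ with $i=0,\ldots,I-1$ in turn, replace $W_v+Z_v$ by $Z_{2v}$. Let $T$ be the sum of the later pieces, and let $\eta=3R\sqrt v$. Given $T$, the probability of a set $A\in\calA$ changes by at most $\kappa\beta/\sqrt v$, by (a). If $T\notin A^\eta\setminus A^{-\eta}$, it changes by at most $C\tau$, by (c). Since $T$ contains an independent copy of $W_{m'}$, the cost of this step is at most
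\[
\frac{\kappa\beta}{\sqrt v}\Big(\frac{3\kappa R\sqrt v}{\sqrt{m'}}+2\rho_{m'}\Big)+C\tau.
\]

Finally replace $W_{m'}+Z_{2^Im_0}$ by $Z_m$, at cost at most $2\kappa\beta/\sqrt m$ by (a). By the choice of $m_0$, the coefficients of $\rho_{m'}$ sum to at most $1/8$. So
\[
\rho_m\le\rho_{m'}/8+C\ell\,(\kappa^2R\beta/\sqrt m+\tau).
\]
As $m/2\le m'<m$, this proves (\ref{eq:ind}).

Take $m=n$, and pass from $W_n$ to $S_n$ by (b) and (\ref{eq:smooth}). Since $\lambda b_0/\sqrt n=\tau=\Theta_n^{q/(q+1)}$, we obtain (\ref{eq:sets}).
\end{proof}

\end{document}
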